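\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{definition}[thm]{Definition}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Prob}{\mathbf{P}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\LE}{\operatorname{LE}}
\newcommand{\Esc}{\operatorname{Esc}}
\newcommand{\capa}{\operatorname{cap}}
\newcommand{\saws}{\mathcal{W}}
\newcommand{\Exc}{\mathcal{E}}
\newcommand{\eps}{\varepsilon}

\title{The Growth Exponent of Three-Dimensional Loop-Erased Random Walk is Strictly Less Than $5/3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Loop-erased random walk (LERW) in $\Z^3$ takes about $n^\beta$ steps to reach distance $n$. The best known upper bound, due to Lawler, is the Flory value $\beta\le 5/3$. This paper proves that $\beta<5/3$. We deduce this from a singularity theorem: a fraction of the length of LERW arbitrarily close to one comes from points whose past belongs to a set of paths of polynomially small mass. As further consequences, the probability that a random walk avoids a given LERW is typically much smaller than its mean, and its moments of order greater than one obey no linear scaling law.
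\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Introduction}

Loop-erased random walk is obtained by removing the cycles of a simple random walk in the order in which they appear. Its basic geometric invariant is the \emph{growth exponent} $\beta$, defined by requiring that the path uses $n^{\beta+o(1)}$ steps to travel distance $n$. This exponent fixes the time scale of the natural parametrization, and it governs the intrinsic geometry of the uniform spanning tree.

In the plane the picture is complete. Kenyon \cite{Ken} showed that $\beta=5/4$. Lawler and Viklund \cite{LV} proved that LERW, run at the corresponding speed, converges to SLE$_2$ parametrized by $5/4$-dimensional Minkowski content.

Much of this picture has been extended to $\Z^3$ without knowing the exponent. Kozma \cite{Koz} constructed the scaling limit, and Shiraishi \cite{Shi18} proved that $\beta$ exists. Li and Shiraishi obtained sharp one-point estimates \cite{LS1} and convergence in the natural parametrization \cite{LS2}. An intrinsic characterization of the limit was recently given by Cai, Li and Shiraishi \cite{CLS}. Simulations indicate that $\beta\approx1.624$ \cite{Wil}.

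Lawler \cite{Law88,Law99} proved that $1<\beta\le5/3$. An explicit lower bound has recently been given by Liu \cite{Liu}, but to our knowledge the upper bound has never been improved. The number $5/3$ is the value at $d=3$ of Flory's prediction $(d+2)/3$ for a self-avoiding chain. In the plane the exact solution shows that LERW does not have the Flory exponent. No exact solution is available in three dimensions, and the possibility $\beta=5/3$ has not been excluded. Our main theorem excludes it.

\begin{thm}\label{main}
The growth exponent of loop-erased random walk in $\Z^3$ satisfies $\beta<5/3$.
\end{thm}

See Section~\ref{complete}, and Theorem~\ref{maincomplete} in particular, for the stronger statement that we prove. Theorem~\ref{main} makes several other bounds strict. For example, the scaling limit has Hausdorff dimension $\beta<5/3$ by \cite{Shi19}, and the uniform spanning tree of $\Z^3$ has spectral dimension $6/(3+\beta)>9/7$ by \cite{ACHS}.

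The theorem falls well short of the main problem, which is to find $\beta$. The gap that the proof produces is not explicit, and it is certainly far smaller than the true one.

The starting point is Lawler's observation that the \emph{third} moment of the probability that a random walk avoids a LERW can be estimated sharply \cite{Law95,Law99}. The bound $5/3$ follows from this by H\"older's inequality. We show that a power of $n$ is lost in that step. Arguments that turn a fluctuation on each scale into a strict inequality between exponents go back at least to Bourgain's bound on the dimension of harmonic measure \cite{Bou}, and to Lawler's proof that the Brownian intersection exponent is strictly concave \cite{Law98}. We also adapt an argument of Lyons, Peres and Schramm \cite{LPS}. The remaining inputs are the up-to-constants estimates listed in Proposition~\ref{known}.

\subsection{Overview of the proof of Theorem~\ref{main}}

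Precise definitions are given in Section~\ref{prelim}.

\begin{itemize}
\item Give a self-avoiding path $\omega$ from the origin the weight $m(\omega)$ of all walks whose loop-erasure is $\omega$. Let $e(\omega)$ be the probability that a random walk from the origin avoids $\omega$. Put $Z_\lambda(n)=\sum m(\omega)e(\omega)^\lambda$, summing over paths in the ball of radius $n$.

\item We have
\[
Z_0(n)\le Cn^2,\qquad Z_1(n)\ge cn^\beta,\qquad Z_3(n)\le Cn .
\]
The middle bound holds because, after reversing the paths, $Z_1$ counts the steps of LERW. H\"older's inequality $Z_1\le Z_0^{2/3}Z_3^{1/3}$ gives $\beta\le5/3$.

\item To improve on this we find a set $\Exc_n$ of paths that carries most of $Z_1(n)$ and has $m$-mass at most $n^{2-\delta}$. We then apply H\"older's inequality on $\Exc_n$ only.

\item A path has a \emph{trap} at scale $R$ if a random walk crossing from radius $R$ to radius $8R$ avoids it with probability at most $\eps$. In Section~\ref{traps} we show that LERW makes a trap at each scale with conditional probability at least $p=p(\eps)>0$.

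\item We thin the traps so that this conditional probability is exactly $p$. Under $m$, their density among the scales is then at least $p/2$, except on a set $\Exc_n$ of polynomially small relative mass.

\item Under the weight $m\,e$, the mean density of thinned traps is at most $C\eps p$, where $C$ does not depend on $\eps$. This is proved in Section~\ref{lerw}. For small $\eps$ it follows that $\Exc_n$ carries most of $Z_1(n)$.
\end{itemize}

The thinning is what allows the last two steps to be compared. We have no useful estimate of $p$, and the argument does not need one.

\section{Preliminaries}\label{prelim}

\subsection{Discrete set-up and loop-erased random walk}

Constants $c,C$ are positive and universal unless other dependence is indicated. In particular they never depend on the parameter $\eps$.

\begin{itemize}
\item Let $B_r(z)=\{x\in\Z^3:|x-z|<r\}$ and $B_r=B_r(0)$. We write $S$ for simple random walk, $\Prob^x$ for its law started at $x$, and $\tau_r$ for its first exit time from $B_r$.

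\item We write $G_D$ for the Green's function of the walk killed on leaving $D$, and $G=G_{\Z^3}$. Recall that $G(x,y)\asymp(1+|x-y|)^{-1}$.

\item If $A$ is finite, let
\[
\Esc_A(x)=\Prob^x\{S[1,\infty)\cap A=\emptyset\},\qquad \capa(A)=\sum_{x\in A}\Esc_A(x).
\]
For $y\notin A$, the last-exit decomposition gives
\begin{equation}\label{lastexit}
\Prob^y\{S\text{ hits }A\}=\sum_{x\in A}G(y,x)\Esc_A(x).
\end{equation}
For $x\in A$ and $y\notin A$, let $H_A(x,y)$ be the expected number of visits to $y$ by a walk from $x$ before it returns to $A$. By reversal, $H_A(x,y)$ is also the probability that a walk from $y$ first hits $A$ at $x$.

\item A self-avoiding walk (SAW) $\omega=[\omega_0,\dots,\omega_k]$ is identified with its set of vertices when convenient. We write $\oplus$ for concatenation and $\LE$ for chronological loop-erasure. If $\omega_0=0$ and $\omega$ leaves $B_r$, then $\sigma_r(\omega)$ is the first index at which it does so, and
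\[
\omega^r=[\omega_0,\dots,\omega_{\sigma_r}].
\]

\item Give a walk of $j$ steps the weight $6^{-j}$. For a SAW $\omega\subset D$, let $m_D(\omega)$ be the total weight of the walks in $D$ with loop-erasure $\omega$, and put $m=m_{\Z^3}$. We use the following standard facts \cite[Chapter 9]{LL}. The weight $m_D(\omega)$ is increasing in $D$ and is unchanged when $\omega$ is reversed. Also,
\begin{equation}\label{total}
\sum_{\omega:x\to y}m_D(\omega)=G_D(x,y).
\end{equation}
If $A$ and $\xi$ are disjoint SAWs in $D$, and $\xi$ starts at a neighbor of the last vertex of $A$, then
\begin{equation}\label{concat}
m_D(A\oplus\xi)=\tfrac16\,m_D(A)\,m_{D\setminus A}(\xi).
\end{equation}

\item Let $\eta=\LE(S[0,\infty))$ be the infinite LERW from the origin. For a SAW $\omega=[\omega_0,\dots,\omega_k]$ with $\omega_0=0$,
\begin{equation}\label{law}
\Prob\{\eta[0,k]=\omega\}=m(\omega)\Esc_\omega(\omega_k).
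\end{equation}
Given $\eta[0,k]=\omega$, the path $\eta$ has the law of $\LE(\omega\oplus\hat S)$, where $\hat S$ is a walk from $\omega_k$ conditioned never to return to $\omega$. This is the domain Markov property.

\item For a SAW $\omega$ from the origin, define
\[
e(\omega)=\Esc_\omega(0),\qquad X_r(\omega)=\Prob^0\{S[1,\tau_r]\cap\omega^r=\emptyset\}.
\]
The first is used for finite $\omega$, and the second when $\omega$ leaves $B_r$.

\item Let $\saws_n$ be the set of SAWs that start at the origin and are contained in $B_n$. For $\lambda\ge0$ let
\[
Z_\lambda(n)=\sum_{\omega\in\saws_n}m(\omega)\,e(\omega)^\lambda ,
\]
where $e(\omega)^0=1$. By \eqref{total}, $Z_0(n)$ lies between $\sum_yG_{B_n}(0,y)$ and $\sum_{y\in B_n}G(0,y)$. Hence $Z_0(n)\asymp n^2$.
\end{itemize}

We use the discrete Harnack inequality and the invariance principle without further comment; see \cite{LL}.

\subsection{Known estimates in three dimensions}

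\begin{prop}[\cite{Shi18,LS1,SS,HLS}]\label{known}
The growth exponent $\beta$ satisfies $\beta>1$, and the following hold for all $n,r\ge1$.
\begin{enumerate}
\item[(a)] $\E[\sigma_n(\eta)]\asymp n^\beta$.
\item[(b)] $\E[X_r(\eta)]\le C\,r^{\beta-2}$.
\item[(c)] If $2r\le|z|\le n$, then $\Prob\{\eta^n\cap B_r(z)\ne\emptyset\}\le C\,(r/|z|)^{3-\beta}$.
\end{enumerate}
\end{prop}

The relations between length, escape probabilities and ball-hitting probabilities are from \cite{Shi18,SS}. Their pure power-law form is from \cite{LS1}, and \cite{HLS} has sharp asymptotics for the ball-hitting probability. Some of these results are stated there for the loop-erasure of a walk stopped on a sphere. Up to the first exit from the ball of a quarter of the radius, that process and $\eta$ have comparable laws \cite{Mas,Shi18}, which gives the versions above.

We next explain why $Z_1$ is a length. If $\omega=[\omega_0,\dots,\omega_k]\in\saws_n$, let
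\[
\bar\omega=[\omega_k-\omega_k,\ \omega_{k-1}-\omega_k,\ \dots,\ \omega_0-\omega_k].
\]
This is a SAW from $0$ to $z=-\omega_k$. The map $\omega\mapsto\bar\omega$ is a bijection from $\saws_n$ onto the set of SAWs from the origin that lie in the ball of radius $n$ about their last vertex. By reversal and translation invariance, and by \eqref{law},
\begin{equation}\label{reversal}
m(\omega)\,e(\omega)=m(\bar\omega)\Esc_{\bar\omega}(z)=\Prob\{\eta[0,k]=\bar\omega\}.
\end{equation}
So $m\,e$ describes the past of LERW as seen from a typical point of the path. Every index $k<\sigma_{n/2}(\eta)$ satisfies $\eta[0,k]\subset B_n(\eta_k)$. Therefore Proposition~\ref{known}(a) gives a constant $c_1>0$ such that, for $n\ge2$,
\begin{equation}\label{Z1}
Z_1(n)\ge\E[\sigma_{n/2}(\eta)]\ge c_1n^\beta .
\end{equation}

\subsection{Complete statement of main result}\label{complete}

\begin{thm}\label{maincomplete}
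For every $a>0$ there exists $\delta>0$ such that, for all sufficiently large $n$, there is a set $\Exc_n\subset\saws_n$ with
\begin{equation}\label{singular}
\sum_{\omega\in\Exc_n}m(\omega)\le n^{2-\delta},\qquad
\sum_{\omega\in\saws_n\setminus\Exc_n}m(\omega)\,e(\omega)\le a\,n^\beta .
\end{equation}
Consequently the following hold.
\begin{enumerate}
\item[(i)] There is $\delta_0>0$ such that, for every $\lambda>1$ and all large $n$,
\[
Z_\lambda(n)\ge (c_1/2)^\lambda\, n^{2-\lambda(2-\beta)+(\lambda-1)\delta_0}.
\]
\item[(ii)] If $\omega\in\saws_n$ is sampled from $m/Z_0(n)$, then $n^{2-\beta}e(\omega)\to0$ in probability, although its expectation stays bounded away from zero.
\item[(iii)] $\beta\le\frac53-\frac23\delta_0$.
\end{enumerate}
\end{thm}

\section{Core argument}

\subsection{Setup}

\begin{definition}
Let $\eps\in(0,1)$ and $R\ge1$. A SAW $\omega$ from the origin is an \emph{$(\eps,R)$-trap} if it leaves $B_{8R}$ and
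\[
\max_{R\le|x|<R+1}\Prob^x\{S[0,\tau_{8R}]\cap\omega^{8R}=\emptyset\}\le\eps .
\]
\end{definition}

\begin{prop}\label{trapprop}
For every $\eps\in(0,1)$ there exist $p=p(\eps)\in(0,1)$ and $R_0=R_0(\eps)$ such that, for all $R\ge R_0$,
\[
\Prob\{\eta\text{ is an $(\eps,R)$-trap}\mid\eta^R\}\ge p .
\]
\end{prop}

\begin{proof}
See Section~\ref{traps}.
\end{proof}

Fix $\eps$, and take $p$ and $R_0\ge10$ as in the proposition. For $R\ge R_0$ define
\[
\theta_R(\omega)=\frac{p}{\Prob\{\eta\text{ is an $(\eps,R)$-trap}\mid\eta^R=\omega^R\}}
\]
if $\omega$ is an $(\eps,R)$-trap, and $\theta_R(\omega)=0$ otherwise. The conditioning event has positive probability by \eqref{law}, since a walk can escape from the last vertex of $\omega^R$. The function $\theta_R$ takes values in $[0,1]$, depends only on $\omega^{8R}$, and satisfies
\begin{equation}\label{thin}
\E[\theta_R(\eta)\mid\eta^R]=p .
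\end{equation}

We need three estimates. They are proved in Section~\ref{lerw}.

\begin{prop}\label{third}
For all $n\ge1$ we have $Z_3(n)\le Cn$.
\end{prop}

\begin{lemma}\label{compare}
Suppose that $\rho\ge10$, $B_{4\rho}\subset D\subset\Z^3$ and $y\in D\setminus B_{4\rho}$. For every function $f\ge0$,
\[
\sum_{\omega:0\to y}m_D(\omega)f(\omega^\rho)\le C\,G_D(0,y)\,\E[f(\eta^\rho)] .
\]
\end{lemma}

\begin{prop}\label{palm}
There is a universal constant $C_1$ such that, for all $\eps\in(0,1)$, $R\ge R_0(\eps)$ and $n\ge1$,
\[
\sum_{\omega\in\saws_n}m(\omega)\,e(\omega)\,\theta_R(\omega)\le C_1\left(\eps\,p\,n^\beta+R^2\right).
\]
\end{prop}

\subsection{Proof of Theorem~\ref{maincomplete}}

We may assume that $a<C_1$. Put $\eps=a/(4C_1)$, and take the corresponding $p$ and $R_0$. Let $\mathcal R$ be the set of powers $R$ of $8$ such that $R\ge R_0$ and $8R\le\sqrt n$. Write $J=|\mathcal R|$. For large $n$ we have $J\ge\frac15\log n$. Define
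\[
\Theta(\omega)=\sum_{R\in\mathcal R}\theta_R(\omega),\qquad
\Exc_n=\{\omega\in\saws_n:\Theta(\omega)<pJ/2\}.
\]

We first bound the mass of $\Exc_n$. By \eqref{thin}, the variables $\theta_R(\eta)-p$, $R\in\mathcal R$, are martingale differences bounded by $1$. Azuma's inequality gives
\[
\Prob\{\Theta(\eta)<pJ/2\}\le e^{-p^2J/8}\le n^{-p^2/40}.
\]
Let $\rho=\sqrt n$. If $\omega$ leaves $B_\rho$, then $\Theta(\omega)$ is a function of $\omega^\rho$. We use \eqref{total} for paths that end in $B_{4\rho}$, and Lemma~\ref{compare} with $D=\Z^3$ for the others. This gives
\[
\sum_{\omega\in\Exc_n}m(\omega)
\le\sum_{y\in B_{4\rho}}G(0,y)+Cn^{-p^2/40}\sum_{y\in B_n}G(0,y)
\le Cn+Cn^{2-p^2/40}.
\]
The first bound in \eqref{singular} follows for large $n$, with $\delta=p^2/50$.

On the complement of $\Exc_n$ we have $1\le2\Theta/(pJ)$. Hence Proposition~\ref{palm} gives
\[
\sum_{\omega\in\saws_n\setminus\Exc_n}m(\omega)e(\omega)
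\le\frac{2}{pJ}\sum_{R\in\mathcal R}C_1\left(\eps pn^\beta+R^2\right)
\le\frac a2\,n^\beta+\frac{2C_1}{p}\,n .
\]
Since $\beta>1$, this is at most $an^\beta$ for large $n$. This proves \eqref{singular}.

To prove (i), take $a=c_1/2$ and let $\delta_0$ be the corresponding value of $\delta$. By \eqref{Z1}, \eqref{singular} and H\"older's inequality,
\[
\frac{c_1}2\,n^\beta\le\sum_{\omega\in\Exc_n}m(\omega)e(\omega)
\le\left(n^{2-\delta_0}\right)^{1-1/\lambda}Z_\lambda(n)^{1/\lambda}.
\]
Rearranging gives (i).

For (ii), fix $t>0$. By \eqref{singular} and Markov's inequality, the $m$-mass of the set $\{\omega\in\saws_n:e(\omega)\ge tn^{\beta-2}\}$ is at most $n^{2-\delta}+(a/t)n^2$. Since $Z_0(n)\asymp n^2$ and $a$ is arbitrary, the convergence follows. The assertion about the expectation follows from \eqref{Z1}.

Finally, take $\lambda=3$ in (i) and compare with Proposition~\ref{third}. We obtain $3\beta-4+2\delta_0\le1$. This proves (iii), and with it Theorem~\ref{main}. \qed

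\section{LERW estimates}\label{lerw}

\subsection{The third moment: proof of Proposition~\ref{third}}

This estimate is essentially due to Lawler. We include a proof because we need it in this particular form.

Let $S'$ be a random walk started at $x\in B_{4n}$ and independent of $\eta$. Let $\gamma$ be a SAW from $0$ to a point $z$, with $\gamma\subset B_n(z)$ and $x\notin\gamma$. Consider the event that
\begin{itemize}
\item $\eta$ begins with $\gamma$, and
\item $S'$ first hits $\gamma$ at $z$, and does not visit $\gamma$ afterwards.
\end{itemize}
By \eqref{law} and the strong Markov property, its probability is
\[
m(\gamma)\Esc_\gamma(z)\cdot H_\gamma(z,x)\Esc_\gamma(z).
\]
On this event, $z$ is the first vertex of $\eta$ that belongs to the range of $S'$. Therefore the events for different $\gamma$ are disjoint. Summing over $\gamma$ and then over $x$, we get
\begin{equation}\label{firsthit}
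\sum_\gamma m(\gamma)\Esc_\gamma(z)^2\sum_{x\in B_{4n}\setminus\gamma}H_\gamma(z,x)\le|B_{4n}|\le Cn^3 .
\end{equation}

A walk from $z$ leaves $B_{2n}(z)$ before returning to $\gamma$ with probability at least $\Esc_\gamma(z)$. Once it has done so, the expected number of further steps before it leaves $B_{3n}(z)\setminus B_n(z)$ is at least $cn^2$. This annulus lies in $B_{4n}\setminus\gamma$, because $|z|<n$. So the inner sum in \eqref{firsthit} is at least $cn^2\Esc_\gamma(z)$, and hence
\[
\sum_\gamma m(\gamma)\Esc_\gamma(z)^3\le Cn .
\]
Under the bijection $\gamma=\bar\omega$, the left-hand side equals $Z_3(n)$. \qed

\subsection{Initial segments: proof of Lemma~\ref{compare}}

This is a standard comparison; see \cite{Mas} for related statements. Fix a possible value $A$ of $\omega^\rho$, and let $a$ be its last vertex. By \eqref{concat} and \eqref{total}, the total $m_D$-weight of the SAWs from $0$ to $y$ that begin with $A$ is
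\[
m_D(A)\sum_{y'\sim a,\ y'\notin A}\tfrac16\,G_{D\setminus A}(y',y).
\]
A walk from $a$ to $y$ must leave $B_{2\rho}$. So this weight is at most
\[
m(A)\;\Prob^a\{S[1,\tau_{2\rho}]\cap A=\emptyset\}\;\max_{2\rho\le|x|<2\rho+1}G_D(x,y).
\]
The function $G_D(\cdot,y)$ is nonnegative and harmonic in $B_{4\rho}$, so the maximum is at most $CG_D(0,y)$. A walk started outside $B_{2\rho}$ avoids $B_{\rho+1}$ forever with probability at least $c$. So the middle factor is at most $C\Esc_A(a)$. By \eqref{law}, the weight is therefore at most $CG_D(0,y)\Prob\{\eta^\rho=A\}$. Multiply by $f(A)$ and sum over $A$. \qed

\subsection{Points inside traps: proof of Proposition~\ref{palm}}

Since $e\le1$ and $\theta_R\le1$, the paths $\omega$ that end in $B_{80R}$ contribute at most
\[
\sum_{y\in B_{80R}}G(0,y)\le CR^2 .
\]

For the other paths we use \eqref{reversal}. Fix $z$ with $80R\le|z|<n$, and consider the paths $\omega\in\saws_n$ for which $\bar\omega$ ends at $z$. Write
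\[
\bar\omega=A\oplus\xi ,
\]
where $A$ is the part of $\bar\omega$ up to its first vertex $a$ in $B_{40R}(z)$. Then $A\subset B_{2n}$, and the set $D=\Z^3\setminus A$ contains $B_{40R-1}(z)$. The path $\xi$ runs in $D$ from a neighbor $y'$ of $a$ to $z$, and $|y'-z|\ge40R-2\ge32R$. Let $\xi^*$ be the reversal of $\xi$, translated to start at the origin. This is an initial segment of $\omega$ that leaves $B_{8R}$. In particular, $\theta_R(\omega)=\theta_R(\xi^*)$.

Let $h(x)=\Prob^x\{S[0,\infty)\cap A=\emptyset\}$. This function is nonnegative and harmonic in $D$, so
\begin{equation}\label{harnack}
h(x)\asymp h(z),\qquad|x-z|\le8R+1 .
\end{equation}

Suppose that $\theta_R(\xi^*)>0$. A walk from $z$ that escapes from $A\oplus\xi$ must do three things in turn. It must avoid $\xi$ until it reaches distance $R$ from $z$. It must then pass through the trap to distance $8R$. Finally it must avoid $A$ forever. By the strong Markov property and \eqref{harnack},
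\[
\Esc_{A\oplus\xi}(z)\le X_R(\xi^*)\cdot\eps\cdot C\,h(z).
\]

We now sum over $\xi$ with $A$ fixed. Use \eqref{concat}, and apply Lemma~\ref{compare}, centered at $z$, with $\rho=8R$ and $f=X_R\theta_R$. We obtain
\begin{align}
\sum_\xi m(A\oplus\xi)\Esc_{A\oplus\xi}(z)\,\theta_R(\xi^*)
&\le C\eps\,m(A)\,h(z)\sum_{y'\sim a,\ y'\in D}\tfrac16\,G_D(y',z)\,\E[X_R(\eta)\theta_R(\eta)]\notag\\
&=C\eps\,m(A)\,h(z)\,H_A(a,z)\;p\,\E[X_R(\eta)].\label{inner}
\end{align}
The equality uses \eqref{thin} and the fact that $X_R(\eta)$ is a function of $\eta^R$.

Let $q(x)$ be the probability that a walk from $a$ enters $B_{8R}(z)$ before returning to $A$, and first does so at $x$. For such $x$ we have $G_D(x,z)\le C/R$. Using \eqref{harnack} again,
\[
h(z)H_A(a,z)=h(z)\sum_xq(x)G_D(x,z)\le\frac CR\sum_xq(x)h(x)\le\frac CR\,\Esc_A(a).
\]
By \eqref{law} and Proposition~\ref{known}(b), the right-hand side of \eqref{inner} is therefore at most
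\[
C\,\eps\,p\,R^{\beta-3}\;\Prob\{\eta\text{ begins with }A\}.
\]

The events $\{\eta\text{ begins with }A\}$ are disjoint for different $A$. Each of them implies that $\eta^{2n}$ meets $B_{40R}(z)$. By Proposition~\ref{known}(c), the total contribution of the point $z$ is at most
\[
C\,\eps\,p\,R^{\beta-3}\,(R/|z|)^{3-\beta}=C\,\eps\,p\,|z|^{\beta-3}.
\]
Summing over $0<|z|<n$ gives $C\eps pn^\beta$. None of the constants depends on $\eps$. \qed

\section{Construction of traps}\label{traps}

In this section we prove Proposition~\ref{trapprop}. We steer the underlying random walk through a dense family of small balls. In each ball it leaves behind a piece of its loop-erasure that has substantial capacity and is never erased.

\subsection{Capacity of a piece of the loop-erasure}

Let $\pi$ be any finite nearest neighbor path ending at a point $x$, and let $S$ start at $x$. Let $t$ and $T$ be the first exit times of $S$ from $B_{r/2}(x)$ and $B_r(x)$, respectively. Let $L'$ be the longest initial segment of $\LE(\pi\oplus S[0,T])$ whose vertices all belong to $\pi\cup S[0,t]$. Put
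\[
K=L'\cap B_{r+1}(x).
\]

\begin{lemma}\label{caplemma}
There is $c_0>0$ such that, for all sufficiently large $r$ and all $x$ and $\pi$,
\[
\Prob^x\{\capa(K)\ge c_0r\}\ge c_0 .
\]
\end{lemma}

\begin{proof}
We follow the method of \cite{LPS}. Let $Y$ be an independent random walk started at a point $y$ with $2r\le|y-x|\le3r$. For integers $k,l\ge0$ consider the event
\[
E_{k,l}=\{k\le t,\ S_k=Y_l\in B_{r/4}(x)\}.
\]
On this event, let $L^k=\LE(\pi\oplus S[0,k])$, and let $T_l$ be the first time after $l$ at which $Y$ is outside $B_r(x)$. Let $j$ be the smallest index of a vertex of $L^k$ visited by $S[k,T]$. Let $i$ be the smallest index of a vertex of $L^k$ visited by $Y[l,T_l]$. Both exist, because $L^k$ ends at $S_k=Y_l$. Define
\[
N=\sum_{k,l}1_{E_{k,l}},\qquad N'=\sum_{k,l}1_{E_{k,l}\cap\{i\le j\}} .
\]

Given $S[0,k]$ and $Y[0,l]$, on $E_{k,l}$ the paths $S[k,T]$ and $Y[l,T_l]$ are independent and identically distributed. So $i\le j$ has conditional probability at least $1/2$, and $\E[N']\ge\E[N]/2$.

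By the definition of $j$, the path $L^k[0,j]$ is an initial segment of $\LE(\pi\oplus S[0,T])$. Its vertices lie in $\pi\cup S[0,t]$, so it is an initial segment of $L'$. If $i\le j$, then $Y[l,T_l]$ visits this segment. Thus $N'>0$ implies that $Y$ hits $K$.

In the next two displays, $z$ and $w$ range over $B_{r/4}(x)$. We have
\[
\E[N]=\sum_zG_{B_{r/2}(x)}(x,z)\,G(y,z)\ge cr .
\]
Ordering the two visits made by each walk, and using $G(y,z)\le C/r$, we also have
\[
\E[N^2]\le\frac Cr\sum_{z,w}G(x,z)\,G(z,w)^2\le Cr^2 .
\]
Since $N'\le N$, the Cauchy--Schwarz inequality gives
\[
\Prob\{Y\text{ hits }K\}\ge\frac{\E[N']^2}{\E[N^2]}\ge c .
\]
By \eqref{lastexit}, $\Prob\{Y\text{ hits }K\mid S\}\le C\capa(K)/r$. Hence $\E[\capa(K)]\ge cr$. Since $\capa(K)\le Cr$ always holds, the lemma follows.
\end{proof}

Let $u=(1,0,0)$. By the invariance principle there is a universal $\kappa\in(0,1/10)$ such that, for large $r$, the angle between $S_T-x$ and $u$ is less than $2\kappa$ with probability at most $c_0/2$. Call the path $S[0,T]$ \emph{successful} if $\capa(K)\ge c_0r$ and this angle is at least $2\kappa$. For every $\pi$, success has probability at least $c_0/2$.

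We also record how such sets are hit. Suppose that $K\subset B_{r+1}(x)$, $\capa(K)\ge c_0r$ and $|y-x|\le12r$. Let $\Lambda\ge20$. By \eqref{lastexit} and the strong Markov property, a walk from $y$ hits $K$ before leaving $B_{\Lambda r}(x)$ with probability at least
\[
\capa(K)\left(\frac cr-\frac C{\Lambda r}\right).
\]
So we can fix universal constants $\Lambda\ge20$ and $c_2\in(0,1)$ such that, for large $r$,
\begin{equation}\label{localhit}
\Prob^y\{S\text{ hits }K\text{ before leaving }B_{\Lambda r}(x)\}\ge c_2 .
\end{equation}

\subsection{Proof of Proposition~\ref{trapprop}}

\noindent\textbf{Step 1: Removing the conditioning.}
Condition on $\eta^R=A$, and use the domain Markov property to write $\eta=\LE(A\oplus\hat S)$. Run $\hat S$ until it first leaves $B_{2R}$, say at $x$. Let $\pi_0$ be $A$ followed by this part of $\hat S$.

The rest of $\hat S$ is a random walk from $x$ conditioned to avoid $A$. For large $R$, a walk that avoids $B_{3R/2}$ also avoids $A$. So the conditioning can only increase the probability of an event on which the walk avoids $B_{3R/2}$. It therefore suffices to find $p>0$ such that, for large $R$,
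\begin{equation}\label{goal}
\Prob^x\{S\text{ avoids }B_{3R/2}\text{ and }\LE(\pi_0\oplus S)\text{ is an $(\eps,R)$-trap}\}\ge p ,
\end{equation}
uniformly over paths $\pi_0\subset B_{2R+1}$ from $0$ to a point $x$ with $|x|\ge2R$.

\medskip
\noindent\textbf{Step 2: The route.}
Choose $s\in(0,1/(8\Lambda))$ so small that
\begin{equation}\label{schoice}
(1-c_2)^{\lfloor1/(4\Lambda s)\rfloor}\le\eps .
\end{equation}
We describe a route in $\R^3$, which will later be dilated by $R$. Let $v_1,\dots,v_M$ be a maximal $10s$-separated subset of the shell $\{4\le|v|\le5\}$. Every point of the shell is within distance $10s$ of some $v_i$. The closed balls $\mathcal B_i$ of radius $3s$ about the $v_i$ are disjoint and lie in $\{3<|v|<7\}$.

Choose pairwise disjoint simple polygonal arcs $\Gamma_0,\dots,\Gamma_M$ with the following properties.
\begin{itemize}
\item For $0\le i<M$, the arc $\Gamma_i$ ends with the segment from $v_{i+1}+3su$ to $v_{i+1}$.
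\item For $1\le i\le M$, the arc $\Gamma_i$ begins with the segment from $v_i-\frac32su$ to $v_i-3su$.
\item The arc $\Gamma_0$ begins with a radial segment from $\{|v|=5/2\}$ to $\{|v|=3\}$. The arc $\Gamma_M$ ends with a radial segment from $\{|v|=7\}$ to $\{|v|=15/2\}$.
\item Apart from these segments, the arcs lie in $\{3<|v|<7\}\setminus\bigcup_i\mathcal B_i$.
\end{itemize}
Such arcs can be chosen one after another, since finitely many disjoint balls and polygonal arcs do not disconnect a three-dimensional shell.

Put $O_0=\{3/2<|v|<3\}$ and $O_{M+1}=\{|v|>7\}$. For $1\le i\le M$, let $O_i$ be the set of $v$ such that $\frac34s<|v-v_i|<2s$ and the angle between $v-v_i$ and $u$ exceeds $\kappa$. Let $U_i$ be the open $w$-neighborhood of $\Gamma_i$, and put
\[
V_i=O_i\cup U_i\quad(0\le i<M),\qquad V_M=O_M\cup U_M\cup O_{M+1}.
\]
These sets are open and connected. Write $\mathcal D(v,\rho)$ for the open Euclidean ball of radius $\rho$ about $v$. For $1\le i\le M$ define
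\begin{align*}
\mathcal P_i&=\mathcal D(0,2.1)\cup\bigcup_{0\le j<i}V_j\cup\bigcup_{1\le j<i}\mathcal D(v_j,1.1s)\cup\mathcal D(v_i,0.6s),\\
\mathcal F_i&=\bigcup_{i\le j\le M}V_j\cup\bigcup_{i<j\le M}\mathcal D(v_j,1.1s).
\end{align*}
We fix $w\in(0,\kappa s/100)$ so small that, for every $i$,
\begin{equation}\label{disjoint}
\mathcal P_i\cap\mathcal F_i=\emptyset,\qquad\mathcal P_i\subset\mathcal D(0,7).
\end{equation}
This is possible by the choice of the arcs. Note in particular that the incoming tube $U_{i-1}$ crosses the annulus $\{\frac34s<|v-v_i|<2s\}$ inside the cone that was removed to form $O_i$.

\medskip
\noindent\textbf{Step 3: Following the route.}
Let $r=sR$. We require the walk $S$ to do the following, in order.
\begin{itemize}
\item It stays in $RV_0$ until it comes within distance $wR/2$ of $Rv_1$, at a point $x_1$.
\item For $i=1,\dots,M$, its path from $x_i$ until it leaves $B_r(x_i)$ is successful. Here $\pi$ is the whole path up to the arrival at $x_i$, including $\pi_0$. Let $t_i$ be the time at which this path leaves $B_{r/2}(x_i)$. Let $L_i'$ and $K_i$ be the corresponding $L'$ and $K$.
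\item If $i<M$, it then stays in $RV_i$ until it comes within distance $wR/2$ of $Rv_{i+1}$, at a point $x_{i+1}$. If $i=M$, it then stays in $RV_M$ forever.
\end{itemize}

After division by $R$, the starting point $x$ lies in a fixed compact subset of $O_0$. Likewise, a successful path from $x_i$ ends in a fixed compact subset of $O_i$. By the invariance principle, each passage through a set $RV_i$ has conditional probability at least some $c(\eps)>0$ for large $R$. For the last passage we also use that a walk at distance $8R$ from the origin stays at distance greater than $7R$ forever with probability bounded below.

By the strong Markov property, all the requirements are met with probability at least
\[
p:=c(\eps)^{M+1}(c_0/2)^M .
\]
When they are met, $S$ avoids $B_{3R/2}$. Moreover, $\pi_0\cup S[0,t_i]$ lies in $R\mathcal P_i$, while the walk after the $i$-th successful path stays in $R\mathcal F_i$. By \eqref{disjoint}, the later walk never visits $L_i'$. So $L_i'$ is an initial segment of $\omega=\LE(\pi_0\oplus S)$. It lies in $B_{7R}$, and therefore
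\[
K_i\subset\omega^{8R},\qquad i=1,\dots,M .
\]

\medskip
\noindent\textbf{Step 4: The resulting path is a trap.}
Start an independent walk at a point $y$ with $R\le|y|<R+1$. For $0\le k<\lfloor1/(4\Lambda s)\rfloor$, consider the first time at which its distance from the origin is at least $4R+2k\Lambda r$.

At this time the walk is in the shell $\{4R\le|v|\le5R\}$, so it is within distance $12r$ of some $x_i$. By \eqref{localhit}, it then hits $K_i$ before leaving $B_{\Lambda r}(x_i)$ with conditional probability at least $c_2$. During this attempt the walk moves at most $(\Lambda+12)r+1$, which is less than $2\Lambda r-1$ for large $R$. So the attempt ends before the next one begins, and all attempts end before time $\tau_{8R}$.

By \eqref{schoice}, the walk avoids $\omega^{8R}$ up to time $\tau_{8R}$ with probability at most $\eps$. Thus $\omega$ is an $(\eps,R)$-trap, and \eqref{goal} follows. \qed

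\appendix
\section{Summary of notation}

\begin{center}
\begin{tabular}{l|p{9.2cm}}
\textbf{Notation}&\textbf{Meaning}\\\hline
$\eta$, $\beta$&Infinite LERW in $\Z^3$ and its growth exponent.\\
$\omega^r$&The path $\omega$ up to its first exit from $B_r$.\\
$m_D(\omega)$, $m(\omega)$&Weight of the walks in $D$, or in $\Z^3$, with loop-erasure $\omega$.\\
$\Esc_A(x)$&Probability that a walk from $x$ avoids $A$ at all positive times.\\
$e(\omega)$, $X_r(\omega)$&Probability that a walk from $0$ avoids $\omega$ forever, or avoids $\omega^r$ until it leaves $B_r$.\\
$\saws_n$&SAWs from the origin contained in $B_n$.\\
$Z_\lambda(n)$&$\sum_{\omega\in\saws_n}m(\omega)e(\omega)^\lambda$.\\
$\theta_R$, $p$&Thinned indicator of a trap at scale $R$, and its conditional mean.\\
$\Exc_n$&Paths in $\saws_n$ with atypically few thinned traps.\\\hline
\end{tabular}
\end{center}

\end{document}
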